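\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\bG{\mathbf G}
\newcommand\oo{\mathfrak o}
\newcommand\pp{\mathfrak p}
\newcommand\fa{\mathfrak a}
\newcommand\fd{\mathfrak d}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fv{\mathfrak v}
\newcommand\ux{\underline x}
\newcommand\uX{\underline X}
\newcommand\card[1]{\lvert#1\rvert}
\DeclareMathOperator\ac{ac}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Mat{Mat}
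\DeclareMathOperator\ord{ord}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\vol{vol}

\title[Character sums and Onn's conjecture]{Character sums over finite
local rings, and Onn's conjecture in large residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We express certain character sums, for groups over the finite quotients
of a compact discrete valuation ring, in terms of orders of modules in
the Lie algebra.  We deduce that the character degrees of such a group
depend only on the residue field and the level, as Onn conjectured for
general linear groups, once the residual characteristic exceeds a bound
that is independent of the level.
\end{abstract}
\maketitle

\section{Introduction}

In \cite[Conjecture 1.2]{onn}, Onn conjectures that the complex group
algebra of the automorphism group of a finite module
\(\bigoplus_{i=1}^n \oo/\pp^{\lambda_i}\) over a compact discrete
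valuation ring \(\oo\) depends only on the exponents \(\lambda_i\) and
the cardinality \(q\) of the residue field.  In particular,
\(\GL_n(\Z/p^r)\) and \(\GL_n(\F_p[t]/t^r)\) should have the same
character degrees, with the same multiplicities.  He proves the
conjecture for \(n = 2\).  For \(\GL_n(\oo/\pp^r)\), it is also known
when \(r = 2\) \cite{singla,stasinski-vera}, and when \(n = 3\) and
\(p > 3\) \cite{akov,ops}.  The closest result that we know to ours is
due to Hadas \cite{hadas}.  He treats an arbitrary smooth linear group
scheme, but needs \(p\) to be large in terms of \(r\), so that only
finitely many levels are reached at any given prime.  The difficulty is
that the orbit method \cite{howe} needs an exponential map, and there is
none in characteristic \(p\) once \(r\) exceeds \(p\).

In this paper, we prove Onn's conjecture for all \(p\) greater than a
constant depending only on \(n\), with no condition on the exponents or
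the ramification of \(\oo\).  We prove the same statement for the groups
\(\bG(\oo/\pp^r)\), where \(\bG\) is any affine group scheme of finite
type over \(\Z\), and the constant depends only on \(\bG\)
(Theorem \ref{thm:onn}).  For semisimple \(\bG\) and large \(p\), it
follows that the representation zeta function of \(\bG(\F_q[[t]])\)
\cite{larsen-lubotzky} enjoys the rationality that Jaikin-Zapirain
\cite{jaikin} proved in characteristic \(0\)
(Corollary \ref{cor:zeta}).  To our knowledge, this was previously
available only in types \(A_1\) and \(A_2\).  Our constant is not
explicit.  We say nothing about the remaining primes, or about Onn's
further prediction that the degrees and multiplicities are polynomials
in \(q\).  For general \(\bG\), some primes must be excluded, as
\(\SL_2\) at \(p = 2\) shows \cite{hassain-singla}.

Our argument has parallels with the proof by DeBacker and Spice
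\cite{debacker-spice} that certain sums of supercuspidal characters are
stable.  They convert the indices of subgroups in a character formula
into indices of lattices in the Lie algebra.  No suitable map between
the two kinds of quotient is available, so they compare them one layer
of a filtration at a time \cite[\S4.2]{debacker-spice}.  They then sum
over a packet, and arrive at a Lie-algebra expression whose invariance
is already known \cite[\S5]{debacker-spice}.  We need none of their
theorems.  In this analogy, our packets consist of all the
characters of a given degree, and change of ring takes the place of
stable conjugacy.  As in their setting, the sum over a packet for a
congruence subgroup turns out to be a sum of Fourier transforms of
orbital integrals (Theorem \ref{thm:kirillov}).

In \S\ref{sec:notation}, we describe our groups, and recall two ways of
passing between local rings.  In \S\ref{sec:hulls}, we attach to a set
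of group elements an associative algebra, its `hull', and study the
filtration subgroups that it defines.

The main work is in \S\ref{sec:count}.  By a formula of Frobenius, the
packet sums are known once we can count the ways of writing an element
as a product of \(g\) commutators, for every \(g\).  This formula is
also the starting point of \cite{aizenbud-avni,hadas}.  For one value of
\(g\), the count is independent of the ring for large \(p\); but the
bound on \(p\) that one gets in this way depends on \(g\).  We remove
the dependence by sorting the solutions according to their hulls, in the
spirit of \cite{hall}.  The resulting formula
(Theorem \ref{thm:count}) has three ingredients.
\begin{itemize}
\item An equidistribution statement on the cosets of a normal subgroup.
This holds for all \(g\) at once; see \S\ref{sec:average}.
\item The orders of two subgroups.  These do not involve \(g\), and are
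computed in the Lie algebra in Proposition \ref{prop:comm}.
\item A count in a group of bounded dimension over the residue field.
We do not evaluate it, but show in \S\ref{sec:residual} that it is
determined by commutator relations of bounded length.
\end{itemize}
The applications to character sums occupy \S\ref{sec:sums}.

\section{Notation}
\label{sec:notation}

\subsection{Rings and groups}

\begin{defn}
Let \(\oo\) be a complete discrete valuation ring, with maximal ideal
\(\pp\), residue field \(k\), fraction field \(F\), and valuation
\(\ord\).  We consider two kinds of such ring.  Either \(\oo\) is
\emph{compact}, so that \(k\) is finite, say of cardinality \(q\) and
characteristic \(p\); or \(\oo\) is \emph{auxiliary}, by which we mean
that \(\oo = k[[t]]\) and \(k\) has characteristic \(0\).
\end{defn}

\begin{defn}
\label{defn:groups}
Throughout the paper, we are in one of the following cases.
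\begin{enumerate}
\item[(I)] We fix an affine group scheme \(\bG\) of finite type over
\(\Z\).  After inverting finitely many primes, we may regard it as a
smooth, closed subgroup of some \(\GL_n\).  For \(r \ge 1\), put
\[
A = \Mat_n(\oo/\pp^r), \qquad \Gamma = \bG(\oo/\pp^r), \qquad
\fg = \Lie(\bG) \otimes \oo/\pp^r.
\]
\item[(II)] We fix an integer \(n\).  For
\(\lambda = (\lambda_1 \ge \dotsb \ge \lambda_n \ge 1)\), put
\(r = \lambda_1\) and
\[
A = \End_\oo\Bigl(\bigoplus_{i=1}^n \oo/\pp^{\lambda_i}\Bigr), \qquad
\Gamma = A^\times, \qquad \fg = A.
\]
\end{enumerate}
We call \(r\) (in Case I) or \(\lambda\) (in Case II) the \emph{level},
and put \(R = \oo/\pp^r\).
\end{defn}

We need an algebra that records the adjoint and trivial representations
as well as the defining one.

\begin{defn}
Put \(M = A \times (A \otimes_R A^{\mathrm{op}}) \times R\) and
\(N = n^2 + n^4 + 1\).  We identify \(\Gamma\) and \(\fg\) with their
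images in \(M\) under the maps
\[
x \mapsto (x, x \otimes x^{-1}, 1) \quad\text{and}\quad
X \mapsto (X, X \otimes 1 - 1 \otimes X, 0).
\]
Write \(\epsilon : M \to R\) for the last projection.  The middle factor
of \(M\) acts on \(A\) by left and right multiplication.  The subalgebra
of \(M\) generated by \(\Gamma\) and \(\fg\) thereby acts on \(\fg\).
We denote this action by a dot, so that
\[
x \cdot v = x v x^{-1} \quad\text{and}\quad X \cdot v = [X, v]
\qquad\text{for \(x \in \Gamma\) and \(X, v \in \fg\).}
\]
\end{defn}

In both cases, \(A\) is the quotient of an order in \(\Mat_n(\oo)\) by
an ideal, both of which are cut out by inequalities on the valuations of
matrix entries.  Thus \(M\) is presented in the same way as a quotient
of a full lattice \(\widetilde M \subseteq \oo^N\).  In particular,
every submodule of \(M\) is spanned by \(N\) elements.

\begin{rem}
\label{rem:exp}
If \(\oo\) is auxiliary, then \(\exp\) is a bijection from the nilpotent
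elements of \(\fg\) to the unipotent elements of \(\Gamma\), and it may
be computed in either \(A\) or \(M\).  This is clear in Case II.  In
Case I, let \(f\) belong to the ideal of \(\bG\).  If \(x \in \Gamma\)
is unipotent, then the polynomial \(s \mapsto f(\exp(s\log x))\)
vanishes on \(\Z\), hence identically; so \(\log x \in \fg\).  If
\(X \in \fg\) is nilpotent, then the invariant derivation attached to
\(X\) preserves the ideal of \(\bG\), so every Taylor coefficient of
\(s \mapsto f(\exp sX)\) vanishes.
\end{rem}

\begin{defn}
Write \((x, y) = x y x^{-1} y^{-1}\), and \((S, S')\) for the group
generated by the commutators of elements of \(S\) with elements of
\(S'\).  For tuples \(\ux = (x_1, \dotsc, x_{2g})\) in a group and
\(\uX = (X_1, \dotsc, X_{2g})\) in a Lie ring, put
\[
w(\ux) = \prod_{i=1}^g (x_{2i-1}, x_{2i}) \quad\text{and}\quad
w^+(\uX) = \sum_{i=1}^g [X_{2i-1}, X_{2i}].
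\]
\end{defn}

For a finite group \(K\), an element \(\gamma \in K\), and \(g \ge 1\),
the formula of Frobenius states that
\begin{equation}
\label{eq:frobenius}
\card{\{\ux \in K^{2g} : w(\ux) = \gamma\}}
= \card K^{2g-1} \sum_{\chi \in \Irr K} \chi(\gamma)\chi(1)^{1-2g}.
\end{equation}

\subsection{Large residual characteristic}

We say that \(p\) is \emph{large} if it exceeds a constant that depends
only on \(\bG \subseteq \GL_n\) (in Case I) or on \(n\) (in Case II).
The constant may be increased finitely many times, but it never depends
on \(\oo\), on the level, or on \(g\).  We always require \(p > N\).

\begin{thm}[Ax--Kochen \cite{ax-kochen}, Ershov \cite{ershov}]
\label{thm:ake}
If a first-order sentence in the language of valued fields holds in the
fraction field of every auxiliary ring, then it holds in the fraction
field of every compact ring whose residual characteristic exceeds a
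constant depending only on the sentence.
\end{thm}

\begin{rem}
\label{rem:definable}
A first-order sentence may quantify over the level, over powers of
\(\pp\), and over elements of \(M\), \(\Gamma\), and \(\fg\).  It may
also quantify over submodules, subalgebras, and ideals, since these are
spanned by \(N\) elements; and it may form their sums, products, and
intersections.  The length of a submodule is a difference of valuations
of determinants, hence is definable.

If \(B\) is a subalgebra of \(M\), then \(\dim_k B/\pp B \le N\).  By
Nakayama's lemma, any generating set for \(B\) contains a generating set
with at most \(N\) elements, and \(B\) is spanned by the monomials of
length at most \(N\) in these.  An ideal \(J\) of \(B\) is nilpotent
exactly when \(J^N \subseteq \pp B\).  Thus generation and nilpotence
are first-order conditions.
\end{rem}

The next lemma is a form of the transfer principle of
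\cite{cluckers-loeser}.  We include the standard proof, because we need
to prescribe an arbitrary subset \(Z\) of an affine space over \(k\).
The Denef--Pas language has sorts for \(F\), \(k\), and \(\Z\), and
symbols for \(\ord\) and for the angular component \(\ac\) attached to a
uniformiser.  Haar measure on \(\oo^m\) has total mass \(1\).

\begin{lem}
\label{lem:volume}
Let \(\varphi(b, e, \zeta)\) be a Denef--Pas formula, with
\(b \in \oo^m\), \(e \in \Z^l\), and \(\zeta \in k^s\).  Suppose that
\(p\) exceeds a constant depending only on \(\varphi\).  Then, for every
\(e \in \Z^l\) and \(Z \subseteq k^s\), the number
\[
\vol\bigl\{b \in \oo^m : \{\zeta : \varphi(b, e, \zeta)\} = Z\bigr\}
\]
is the same for all compact rings \(\oo\) with residue field \(k\).
\end{lem}

\begin{proof}
By Pas's elimination of field quantifiers \cite{pas}, there is a finite
tuple \(f\) of non-zero polynomials over \(\Z\) such that, for large
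\(p\), and away from the zeroes of these polynomials, \(\varphi\) is
equivalent to a Boolean combination of residue-field formul\ae{} in
\((\ac f(b), \zeta)\) and value-group formul\ae{} in
\((\ord f(b), e)\).  It therefore suffices to show that the distribution
of \((\ac f(b), \ord f(b))\) depends only on \(k\).

As in \cite{denef}, choose an embedded resolution
\(h : \mathbf Y \to \mathbf A^m\), over \(\Q\), of the product of the
entries of \(f\).  It has good reduction at all large \(p\), and it maps
\(\mathbf Y(\oo)\) bijectively to \(\oo^m\) away from sets of measure
\(0\).  The fibre of \(\mathbf Y(\oo)\) over a point
\(y \in \mathbf Y(k)\) has coordinates identifying it with
\(\pp \times \dotsb \times \pp\), in which the entries of \(f \circ h\),
and the Jacobian of \(h\), are units times monomials.  If we use local
equations for the components of the divisor that are chosen
independently of \(\oo\), then the exponents, and the residues of the
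units in \(f \circ h\), depend only on \(y\).  The result follows by
change of variables.
\end{proof}

\section{Hulls and filtrations}
\label{sec:hulls}

\subsection{Subgroups associated to ideals}

\begin{defn}
A \emph{hull} is a unital \(R\)-subalgebra \(B\) of \(M\) that is
generated by a subset of \(\Gamma\).  Given a hull, put
\[
H = \Gamma \cap B \quad\text{and}\quad I = B \cap \ker\epsilon.
\]
An ideal \(J\) of \(B\) is \emph{admissible} if it is nilpotent, it is
contained in \(I\), and \(IJ = JI\).  For such an ideal, put
\[
U_J = \Gamma \cap (1 + J), \qquad D_J = (H, U_J), \qquad
\fu_J = \fg \cap J, \qquad \fd_J = I \cdot \fu_J.
\]
\end{defn}

Since \(B\) is Artinian, \(H\) is a group, and \(U_J\) is a normal
subgroup of it.  We have \(B = R \oplus I\) and \(H \subseteq 1 + I\).
Since \(B\) is spanned by \(H\), both \(\fu_J\) and \(\fd_J\) are
\(B\)-submodules of \(\fg\).

\begin{rem}
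\label{rem:generators}
If \(B\) is generated by elements \(x_i\) of \(H\), then
\(I = \sum (x_i - 1)B\).  Hence
\(I \cdot \fv = \sum (x_i - 1) \cdot \fv\) for every \(B\)-submodule
\(\fv\) of \(\fg\).  Similarly, if \(B\) is generated by elements
\(X_i\) of \(\fg\), then \(I \cdot \fv = \sum [X_i, \fv]\).
\end{rem}

\begin{defn}
\label{defn:step}
A \emph{step ideal} for a hull \(B\) is either \(\fa = \pp B\), or, in
case \(I\) is nilpotent, \(\fa = I + \pp B\).  Once a step ideal has
been chosen, we write \(U\), \(D\), \(\fu\), and \(\fd\) for the objects
attached to the admissible ideal \(I\fa\), and put \(\bar H = H/U\).
\end{defn}

\begin{rem}
\label{rem:frattini}
Whether a tuple in \(H\) generates \(B\) depends only on its image in
\(\bar H\).  Indeed, if \(\fa = \pp B\), then
\(U = \Gamma \cap (1 + \pp B)\), so \(\bar H\) embeds in the unit group
of \(\bar B = B/\pp B\); and a tuple generates \(B\) exactly when its
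image generates \(\bar B\).  If \(\fa = I + \pp B\), then
\(I\fa = I^2 + \pp I\), and elements of \(I\) generate \(B\) exactly
when they span \(I/I\fa\).
\end{rem}

\subsection{Indices}

The exponential map is not definable, but its effect on each layer of
the \(\pp\)-adic filtration is.  This lets us compare orders layer by
layer, as in \cite[\S4.2]{debacker-spice}.

\begin{lem}
\label{lem:index}
Let \(S \subseteq M^\times\) and \(\fs \subseteq M\) be sets defined,
with common parameters, by fixed first-order formul\ae.  Suppose that,
whenever \(\oo\) is auxiliary, \(\fs\) is an additive group of nilpotent
elements, \(S\) is a group, and \(S = \exp\fs\).  If \(\oo\) is compact,
and \(p\) exceeds a constant depending only on the formul\ae, then \(S\)
and \(\fs\) are groups of the same order.
\end{lem}

\begin{proof}
For \(j \ge 0\), put \(S_j = S \cap (1 + \pp^j M)\) and
\(\fs_j = \fs \cap \pp^j M\).  Put
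\(\ell(y) = \sum_{i=1}^N (-1)^{i-1}(y - 1)^i/i\).  Consider the
assertion that \(S\) and \(\fs\) are groups, that
\((y - 1)^N \in \pp M\) for all \(y \in S\), and that \(\ell(S_j)\) and
\(\fs_j\) have the same image in \(M/\pp^{j+1}M\) for all \(j\).  It is
first order.  It holds for auxiliary \(\oo\), because then
\(S_j = \exp\fs_j\), and \(\ell\) agrees with \(\log\) on \(S_j\) modulo
\(\pp^{j+1}M\).  By Theorem \ref{thm:ake}, it holds for compact \(\oo\).

For \(j \ge 1\), the map \(\ell\) agrees on \(S_j\) with
\(y \mapsto y - 1\), modulo \(\pp^{j+1}M\).  For \(j = 0\), it induces
an injective map on the unipotent elements of \(M/\pp M\), since
\(p > N\).  Thus \(\ell\) induces a bijection
\(S_j/S_{j+1} \to \fs_j/\fs_{j+1}\) for every \(j\).
\end{proof}

\subsection{Commutator subgroups}

The first part of the next lemma is modelled on a familiar argument for
finitely generated nilpotent groups (see \cite[\S1.2]{segal}), with
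generators of an algebra in place of generators of a group.  The second
part resembles Halasi's inclusion for commutators in algebra groups
\cite{halasi}.

\begin{lem}
\label{lem:comm}
Suppose that \(\oo\) is auxiliary.  Let \(B\) be a hull, generated by
\(x_1, \dotsc, x_N \in H\), and \(J\) an admissible ideal.  Then
\(U_J = \exp\fu_J\), and
\[
D_J = \exp\fd_J
= \{(x_1, u_1)\dotsm(x_N, u_N) : u_1, \dotsc, u_N \in U_J\}.
\]
If \(\fa\) is a step ideal, then
\((U_{I\fa}, U_J) \subseteq D_{\fa J}\).
\end{lem}

\begin{proof}
The first equality follows from Remark \ref{rem:exp}.  Since
\(\fu_J \subseteq J\), the Lie algebra \(\fu_J\) is nilpotent, and every
\(B\)-submodule of it is an ideal.  By the Baker--Campbell--Hausdorff
formula, \(\exp\) carries such an ideal to a normal subgroup of \(U_J\),
and its cosets to cosets.  Since \(H\) acts trivially on
\(\fu_J/\fd_J\), we have \(D_J \subseteq \exp\fd_J\).

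We show that every \(y \in \exp\fd_J\) is a product of the stated form.
For \(j \ge 0\), put \(\fu^j = J^j \cdot \fu_J\) and
\(\fd^j = I \cdot \fu^j\).  These vanish for large \(j\).  Since
\(JI = IJ\), we have
\([\fu_J, \fd^j] \subseteq J \cdot \fd^j = \fd^{j+1}\).  Thus
\(\exp\fd^j\) is central in \(U_J\) modulo \(\exp\fd^{j+1}\), and
\[
(x_i, \exp v) = \exp\bigl(v + (x_i - 1) \cdot v\bigr)\exp(-v)
\equiv \exp\bigl((x_i - 1) \cdot v\bigr) \pmod{\exp\fd^{j+1}}
\]
for \(v \in \fu^j\).  Suppose that \(\prod (x_i, u_i) \equiv y\) modulo
\(\exp\fd^j\); for \(j = 0\), we may take all \(u_i = 1\).  By the
identity \((x, uu') = (x, u)\,u(x, u')u^{-1}\), replacing each \(u_i\)
by \(u_i\exp v_i\), with \(v_i \in \fu^j\), multiplies the product by
\(\exp\sum (x_i - 1) \cdot v_i\), modulo \(\exp\fd^{j+1}\).  By
Remark \ref{rem:generators}, this sum may be any element of \(\fd^j\).
We may therefore arrange that the congruence holds modulo
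\(\exp\fd^{j+1}\), and eventually obtain an equality.

For the last statement, note that \(\fa J\) is admissible.  We have
\(\pp B \cdot \fu_J \subseteq \pp J\), and
\((x - 1) \cdot v = (xv - vx)x^{-1} \in IJ\) for \(x \in H\) and
\(v \in \fu_J\).  For either kind of step ideal, it follows that
\(\fa \cdot \fu_J \subseteq \fu_{\fa J}\), hence that
\[
[\fu_{I\fa}, \fu_J] \subseteq I \cdot (\fa \cdot \fu_J)
\subseteq \fd_{\fa J}.
\]
Now \(\fd_{\fa J}\) is an ideal in the nilpotent Lie algebra
\(\fu_{I\fa} + \fu_J\), so \(U_{I\fa}\) and \(U_J\) commute modulo
\(\exp\fd_{\fa J} = D_{\fa J}\).
\end{proof}

\begin{prop}
\label{prop:comm}
Suppose that \(\oo\) is compact and \(p\) is large.  Let \(B\) be a
hull, generated by \(x_1, \dotsc, x_N \in H\), and \(J\) an admissible
ideal.
\begin{enumerate}
\item\label{comm:width}
\(D_J = \{(x_1, u_1)\dotsm(x_N, u_N) : u_1, \dotsc, u_N \in U_J\}\).
\item\label{comm:step}
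\((U_{I\fa}, U_J) \subseteq D_{\fa J}\) for every step ideal \(\fa\).
\item\label{comm:order}
\(\card{U_J} = \card{\fu_J}\) and \(\card{D_J} = \card{\fd_J}\).
\end{enumerate}
\end{prop}

\begin{proof}
Write \(E_J\) for the set on the right in (\ref{comm:width}).  It is
defined by a fixed formula in \(J\) and the \(x_i\).  Statement
(\ref{comm:width}) says that \(E_J\) is a group that contains \((h, u)\)
for all \(h \in H\) and \(u \in U_J\).  Given this, statement
(\ref{comm:step}) says that \((u, u') \in E_{\fa J}\) for all
\(u \in U_{I\fa}\) and \(u' \in U_J\).  By Remark \ref{rem:definable},
these assertions, for all levels, hulls, generators, and ideals, form a
single first-order sentence.  They therefore follow from
Lemma \ref{lem:comm} and Theorem \ref{thm:ake}.  For
(\ref{comm:order}), apply Lemma \ref{lem:index} to the pairs
\((U_J, \fu_J)\) and \((E_J, \fd_J)\).
\end{proof}

\begin{cor}
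\label{cor:width}
With the same hypotheses, let \(P\) be a Sylow \(p\)-subgroup of \(H\).
Then every element of \((P, P)\) is a product of \(N\) commutators of
elements of \(P\).
\end{cor}

\begin{proof}
Let \(B_P\) be the hull generated by \(P\), and put
\(I_P = B_P \cap \ker\epsilon\).  This is a quotient of the augmentation
ideal of the group ring of a \(p\)-group over \(R\), so it is nilpotent,
hence admissible.  Thus \(\Gamma \cap B_P = \Gamma \cap (1 + I_P)\) is a
\(p\)-subgroup of \(H\) containing \(P\), and so equals \(P\).  Apply
Proposition \ref{prop:comm}(\ref{comm:width}) to \(B_P\) and
\(J = I_P\).
\end{proof}

\section{Counting formul\ae}
\label{sec:count}

For the rest of the paper, \(\oo\) is compact and \(p\) is large, except
where we invoke Theorem \ref{thm:ake}.  Until the end of this section,
\(B\) is a hull with a chosen step ideal \(\fa\), and we use the
notation of Definition \ref{defn:step}.

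\subsection{Averaging over a normal subgroup}
\label{sec:average}

\begin{lem}
\label{lem:fixed}
If the class of an irreducible representation \(\sigma\) of \(U\) is
fixed by elements of \(H\) that generate \(B\), then \(\sigma\) is
trivial on \(D\).
\end{lem}

\begin{proof}
By Remark \ref{rem:definable}, we may suppose that the generators are
\(x_1, \dotsc, x_N\).  For \(j \ge 1\), write \(U_j\) and \(D_j\) for
the groups attached to the admissible ideal \(I\fa^j\).  They are
trivial for large \(j\), so there is a least \(j\) such that \(U_j\)
acts in \(\sigma\) by scalars.  The resulting character of \(U_j\) is
fixed by every \(x_i\).  By
Proposition \ref{prop:comm}(\ref{comm:width}), it is trivial on \(D_j\).
If \(j > 1\), then \((U, U_{j-1}) \subseteq D_j\) by
Proposition \ref{prop:comm}(\ref{comm:step}).  By Schur's lemma,
\(U_{j-1}\) then acts by scalars, which is a contradiction.  Thus
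\(j = 1\).
\end{proof}

\begin{prop}
\label{prop:uniform}
If \(\ux \in H^{2g}\) generates \(B\), then the map
\[
U^{2g} \to H, \qquad
(u_1, \dotsc, u_{2g}) \mapsto w(x_1u_1, \dotsc, x_{2g}u_{2g}),
\]
has image \(w(\ux)D\), and all its non-empty fibres have the same
cardinality.
\end{prop}

\begin{proof}
Since \(U/D\) is central in \(H/D\), the image lies in \(w(\ux)D\).  For
\(x, y \in H\), put
\[
T(x, y) = \sum_{u, v \in U} x\,u\,y\,v\,u^{-1}x^{-1}v^{-1}y^{-1}
\in \C[H].
\]
We must show that \(T = \prod_{i=1}^g T(x_{2i-1}, x_{2i})\) is invariant
under translation by \(D\).

For \(\sigma \in \Irr U\), let \(e_\sigma \in \C[U]\) be the associated
central idempotent.  By Schur orthogonality,
\(\sum_{u \in U} u \otimes u^{-1}\) lies in
\(\bigoplus_\sigma e_\sigma\C[U] \otimes e_\sigma\C[U]\).  Thus
\(T(x, y)\) is a sum of terms
\[
x\,a\,y\,b\,a'x^{-1}b'y^{-1}, \qquad\text{with
\(a, a' \in e_\sigma\C[U]\) and \(b, b' \in e_\tau\C[U]\).}
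\]
If such a term is non-zero, then, looking in turn at the factors
\(ba'\), \(ayb\), and \(a'x^{-1}b'\), we see that \(\tau = \sigma\),
that \(y\) fixes \(\sigma\), and that \(x\) fixes \(\sigma\).  The term
then lies in \(e_\sigma\C[H]e_\sigma\).  It follows that \(T\) lies in
the sum of the spaces \(e_\sigma\C[H]\) for which \(\sigma\) is fixed by
every entry of \(\ux\).  By Lemma \ref{lem:fixed}, left translation by
\(D\) is trivial on each of these spaces.
\end{proof}

\subsection{A formula for the number of solutions}

The commutator of two elements of \(H/D\) depends only on their images
in \(\bar H\).  Thus a tuple \(\ux \in \bar H^{2g}\) determines an
element of \(H/D\), which we denote by \(\tilde w(\ux)\).

\begin{defn}
For \(\gamma \in H\), let \(\nu_g(B, \gamma)\) be the number of tuples
\(\ux \in \bar H^{2g}\) that generate \(B\), in the sense of
Remark \ref{rem:frattini}, and satisfy \(\tilde w(\ux) = \gamma D\).
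For \(\gamma \in \Gamma \setminus H\), put \(\nu_g(B, \gamma) = 0\).
\end{defn}

\begin{thm}
\label{thm:count}
Suppose that \(\oo\) is compact and \(p\) is large.  For every level,
every hull \(B\) with a step ideal, every \(g \ge 1\), and every
\(\gamma \in \Gamma\), the number of tuples \(\ux \in \Gamma^{2g}\) that
generate \(B\) and satisfy \(w(\ux) = \gamma\) is
\[
\card\fu^{2g}\,\card\fd^{-1}\,\nu_g(B, \gamma).
\]
\end{thm}

\begin{proof}
By Remark \ref{rem:frattini}, the tuples that generate \(B\) form a
union of cosets of \(U^{2g}\) in \(H^{2g}\).  By
Proposition \ref{prop:uniform}, each coset counted by
\(\nu_g(B, \gamma)\) contains \(\card U^{2g}/\card D\) solutions, and
the others contain none.  Now use
Proposition \ref{prop:comm}(\ref{comm:order}).
\end{proof}

\subsection{The residual factor}
\label{sec:residual}

In this subsection, the step ideal is \(\pp B\), so that
\(\bar H \subseteq \bar B^\times\).  Put
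\[
Q = \{\ux \in \bar H^{2(2N+1)} : \tilde w(\ux) = 1\}.
\]
The use of second homology to control lifts of surface-group
homomorphisms is standard; see, for example, \cite{dunfield-thurston}.

\begin{prop}
\label{prop:residual}
Let \(B\) and \(B'\) be hulls over compact rings \(\oo\) and \(\oo'\)
with the same residue field \(k\).  If there is a \(k\)-algebra
isomorphism \(\bar B \to \bar B'\) that carries \(\bar H\) onto
\(\bar H'\) and \(Q\) onto \(Q'\), then
\(\nu_g(B, 1) = \nu_g(B', 1)\) for all \(g\).
\end{prop}

\begin{proof}
Identify \(\bar B\) with \(\bar B'\).  By Remark \ref{rem:frattini}, the
two notions of generation agree.  It remains to show that
\begin{equation}
\tag{$*$}
\tilde w(\ux) = 1 \quad\text{if and only if}\quad \tilde w'(\ux) = 1,
\end{equation}
for every \(g\) and every \(\ux \in \bar H^{2g}\).

Let \(\bar P\) be a Sylow \(p\)-subgroup of \(\bar H\), and suppose
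first that \(\ux \in \bar P^{2g}\).  Since \(U\) is a \(p\)-group, the
pre-image of \(\bar P\) is a Sylow \(p\)-subgroup of \(H\).  If
\(g > N\), then Corollary \ref{cor:width} lets us replace the first
\(N + 1\) pairs in \(\ux\) by \(N\) pairs from \(\bar P\), without
changing \(\tilde w(\ux)\).  Since the inverse of a commutator is a
commutator, the validity of this replacement says that a certain tuple
of \(2N + 1\) pairs lies in \(Q\).  As \(Q = Q'\), the replacement does
not change \(\tilde w'(\ux)\) either.  We may thus suppose that
\(g \le N\).  After padding \(\ux\) with trivial pairs, we obtain
\((*)\) from the equality \(Q = Q'\).

In general, we may suppose that \(w(\ux) = 1\) in \(\bar H\), since
otherwise both sides of \((*)\) are false.  Let \(\mathcal F\) be the
free group on the set \(\bar H\), and \(\mathcal R\) the kernel of
\(\mathcal F \to \bar H\).  By Hopf's formula \cite[\S II.5]{brown},
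\[
H_2(\bar H, \Z)
= \bigl(\mathcal R \cap (\mathcal F, \mathcal F)\bigr)
/(\mathcal F, \mathcal R).
\]
Thus \(\ux\) defines a class \([\ux] \in H_2(\bar H, \Z)\).  Any lift
\(\mathcal F \to H/D\) induces a homomorphism
\(\tau : H_2(\bar H, \Z) \to U/D\), with
\(\tau[\ux] = \tilde w(\ux)\).  Define \(\tau'\) similarly.  Both
homomorphisms take values in \(p\)-groups, so they vanish on the
prime-to-\(p\) part of \(H_2(\bar H, \Z)\).  By the transfer
\cite[\S III.9]{brown}, the \(p\)-part is the image of
\(H_2(\bar P, \Z)\).  By Hopf's formula for \(\bar P\), every class in
that image is defined by a tuple from \(\bar P\).  The first case
therefore shows that \(\ker\tau = \ker\tau'\), which gives \((*)\).
\end{proof}

\section{Character sums}
\label{sec:sums}

\subsection{Fourier transforms of orbital integrals}
\label{sec:kirillov}

In this subsection, we are in Case I of Definition \ref{defn:groups}.
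Let \(\Gamma_1\) be the kernel of \(\Gamma \to \bG(k)\), and put
\(\fg_1 = \pp\fg\).  Fix an integer \(c \ge 1\), on which the meaning of
`large' may now also depend.  For \(Y \in \fg_1\) such that \(Y^c = 0\)
in \(A\), put \(\exp Y = \sum_{i < c} Y^i/i! \in A\).  This applies, for
example, if \(Y \in \pp^j\fg\) and \(jc \ge r\); or if \(c \ge n\) and
\(Y\) lifts to a nilpotent matrix.  By Remark \ref{rem:exp} and
Theorem \ref{thm:ake}, we have \(\exp Y \in \Gamma_1\).

Call a hull \emph{deep} if it is generated by elements of \(\Gamma_1\).
For a deep hull, \(I \subseteq \pp M\) is nilpotent,
\(H \subseteq \Gamma_1\), and \(\fh = \fg \cap I\) is contained in
\(\fg_1\).  We use the step ideal \(\fa = I + \pp B\).

\begin{lem}
\label{lem:compare}
The deep hulls are exactly the subalgebras of \(M\) that are generated
by elements of \(\fg_1\).  For a deep hull, the maps \(x \mapsto x - 1\)
and \(X \mapsto X\) induce isomorphisms
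\(H/U \cong I/I\fa \cong \fh/\fu\).  If \(\ux \in H^{2g}\) and
\(\uX \in \fh^{2g}\) have the same image in \((I/I\fa)^{2g}\), and \(Y\)
is as above, then
\[
\exp Y \in w(\ux)D \quad\text{if and only if}\quad
Y \in w^+(\uX) + \fd.
\]
\end{lem}

\begin{proof}
Suppose first that \(\oo\) is auxiliary.  Then
\(\Gamma_1 = \exp\fg_1\), and \(X\) and \(\exp X\) generate the same
algebra; this gives the first statement.  The image of \(\fh\) in
\(I/I\fa\) is a subspace that spans, so it is everything.  Since
\(\exp X - 1 \equiv X\) modulo \(I^2\), the second statement follows.
For the third, we may take \(x_i = \exp X_i\).  We have
\([\fh, \fh] \subseteq \fu\) and \([\fh, \fu] \subseteq \fd\), so
\(\fh/\fd\) is nilpotent of class at most \(2\).  By
Lemma \ref{lem:comm} and the Baker--Campbell--Hausdorff formula,
\(w(\ux)D = \exp(w^+(\uX) + \fd)\), as required.

By Theorem \ref{thm:ake} and
Proposition \ref{prop:comm}(\ref{comm:width}), the lemma therefore holds
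for compact \(\oo\), provided that \(g \le 2N + 1\).  If \(g\) is
larger, then Corollary \ref{cor:width}, applied to the \(p\)-group
\(H\), lets us replace the first \(N + 1\) pairs in \(\ux\) by \(N\)
pairs, without changing \(w(\ux)\).  By the case \(g = 2N + 1\) and
\(Y = 0\), the corresponding replacement in \(\uX\) does not change
\(w^+(\uX) + \fd\).  The result follows by induction on \(g\).
\end{proof}

For an orbit \(\Omega\) of \(\Gamma_1\) on the Pontrjagin dual of
\(\fg_1\), define the normalised Fourier transform of the orbital
integral by
\[
\hat O_\Omega(Y) = \card\Omega^{-1/2}\sum_{\xi \in \Omega} \xi(Y).
\]

\begin{thm}
\label{thm:kirillov}
Suppose that \(\oo\) is compact, and that \(p\) exceeds a constant
depending only on \(\bG \subseteq \GL_n\) and \(c\).  For all
\(r, m \ge 1\), and all \(Y \in \fg_1\) such that \(Y^c = 0\),
\[
\sum_{\substack{\chi \in \Irr\Gamma_1 \\ \chi(1) = m}} \chi(\exp Y)
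= \sum_{\card\Omega = m^2} \hat O_\Omega(Y).
\]
In particular, \(\Gamma_1\) has as many irreducible characters of degree
\(m\) as it has coadjoint orbits of cardinality \(m^2\).
\end{thm}

\begin{proof}
Let \(B\) be a deep hull, and suppose that \(\uX \in \fh^{2g}\)
generates \(B\).  We claim that \(w^+\) maps \(\uX + \fu^{2g}\) onto
\(w^+(\uX) + \fd\), with fibres of equal cardinality.  The image lies in
this coset, so it suffices to show that a character \(\xi\) of \(\fh\)
is trivial on \(\fd\) if
\[
\prod_{i=1}^g \sum_{u, v \in \fu}
\xi\bigl([X_{2i-1} + u, X_{2i} + v]\bigr) \ne 0.
\]
Summing first over \(v\), and separately first over \(u\), we find for
each \(j\) an element \(X'_j \in X_j + \fu\) such that \(\xi\) is
trivial on \([X'_j, \fu]\).  The \(X'_j\) generate \(B\), by
Remark \ref{rem:frattini}; so \(\xi\) is trivial on \(\fd\), by
Remark \ref{rem:generators}.  This proves the claim.

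By the claim and Lemma \ref{lem:compare}, the number of tuples
\(\uX \in \fg_1^{2g}\) that generate \(B\) and satisfy
\(w^+(\uX) = Y\) is \(\card\fu^{2g}\card\fd^{-1}\nu_g(B, \exp Y)\).
Summing over the deep hulls, and using Theorem \ref{thm:count}, gives
\begin{equation}
\tag{$*$}
\card{\{\ux \in \Gamma_1^{2g} : w(\ux) = \exp Y\}}
= \card{\{\uX \in \fg_1^{2g} : w^+(\uX) = Y\}}.
\end{equation}

For a character \(\xi\) of \(\fg_1\), let \(\fg_1^\xi\) be the radical
of the pairing \(\xi([\cdot, \cdot])\).  By Fourier inversion, the right
side of \((*)\) is
\(\card{\fg_1}^{2g-1}\sum_\xi \xi(Y)[\fg_1 : \fg_1^\xi]^{-g}\).  Fix a
character \(\psi\) of \(F/\oo\) that is non-trivial on
\(\pp^{-1}/\oo\).  Then \(\xi = \psi \circ \Xi\) for a unique
\(\oo\)-linear map \(\Xi : \fg_1 \to F/\oo\), and the stabilisers of
\(\xi\) and \(\Xi\) in \(\Gamma_1\) agree.  Such maps \(\Xi\) are
parametrised by matrices over \(F\).  Over an auxiliary ring, the
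stabiliser of \(\Xi\) is the exponential of the radical of
\(\Xi([\cdot, \cdot])\).  By Lemma \ref{lem:index}, the stabiliser of
\(\xi\) therefore has order \(\card{\fg_1^\xi}\).  Since
\(\card{\Gamma_1} = \card{\fg_1}\), the orbit of \(\xi\) has cardinality
\([\fg_1 : \fg_1^\xi]\).  By \eqref{eq:frobenius}, the equality \((*)\)
now reads
\[
\sum_{\chi \in \Irr\Gamma_1} \chi(1)^{1-2g}\chi(\exp Y)
= \sum_\Omega \card\Omega^{1/2-g}\hat O_\Omega(Y).
\]
This holds for every \(g \ge 1\), and the functions \(g \mapsto a^{-g}\)
for distinct \(a > 0\) are linearly independent.  The formula follows;
the last statement is the case \(Y = 0\).
\end{proof}

\begin{rem}
The agreement between character degrees and square roots of orbit sizes
is not formal, since it fails for general algebra groups
\cite{jaikin-fake}.  It also does not come from an isomorphism of class
algebras induced by a map of the underlying sets.  Already for
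\(\bG = \GL_1\) and \(\oo = \F_q[[t]]\), the groups \(\Gamma_1\) and
\(\fg_1\) are not isomorphic when \(r > p\).
\end{rem}

\subsection{Change of ring}

We return to the generality of Definition \ref{defn:groups}, and restate
its hypotheses in the theorem.

\begin{thm}
\label{thm:onn}
Let \(\oo\) and \(\oo'\) be compact discrete valuation rings whose
residue fields have the same cardinality, and characteristic \(p\).
\begin{enumerate}
\item[(I)] For every affine group scheme \(\bG\) of finite type over
\(\Z\), there is a constant \(p_0(\bG)\) such that, if
\(p > p_0(\bG)\), then
\[
\C[\bG(\oo/\pp^r)] \cong \C[\bG(\oo'/\pp^{\prime\,r})]
\quad\text{for all \(r \ge 1\).}
\]
\item[(II)] For every \(n\), there is a constant \(p_0(n)\) such that,
if \(p > p_0(n)\), then, for all \(\lambda_1, \dotsc, \lambda_n\), the
automorphism groups of \(\bigoplus_{i=1}^n \oo/\pp^{\lambda_i}\) and
\(\bigoplus_{i=1}^n \oo'/\pp^{\prime\,\lambda_i}\) have isomorphic
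complex group algebras.
\end{enumerate}
\end{thm}

\begin{proof}
Identify the residue fields, and fix the level.  For every hull \(B\),
use the step ideal \(\pp B\).  Let \(a(B)\) and \(d(B)\) be the lengths
of \(\fu\) and \(\fd\).  By \eqref{eq:frobenius} and
Theorem \ref{thm:count},
\begin{equation}
\tag{$*$}
\card\Gamma\sum_{\chi \in \Irr\Gamma}
\Bigl(\frac{\card\Gamma}{\chi(1)}\Bigr)^{2g-2}
= \sum_B q^{2g\,a(B) - d(B)}\nu_g(B, 1)
\end{equation}
for all \(g \ge 1\).  We show that the right side is unchanged when
\(\oo\) is replaced by \(\oo'\).

Let \(\mathcal B \subseteq \Mat_N(\oo)\) be the set of matrices \(b\)
whose columns form a basis for the pre-image in \(\widetilde M\) of some
hull \(B_b\).  The matrices that give the same hull as \(b\) form the
coset \(b\GL_N(\oo)\), which has volume
\(q^{-N\ord\det b}\vol(\GL_N(\oo))\).  The basis \(b\) determines a
surjection \(k^N \to \bar B_b\).  Let \(Z_b \subseteq k^s\) be the
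product of the pre-images, under powers of this surjection, of the graph
of multiplication in \(\bar B_b\), of \(\bar H\), and of \(Q\).  Here
\(s\) depends only on \(N\).

The set \(Z_b\) is non-empty, and determines the kernel of the
surjection.  It therefore determines the triple
\((\bar B_b, \bar H, Q)\) up to isomorphism.  By
Proposition \ref{prop:residual}, we may write
\(\nu_g(B_b, 1) = \nu_g(Z_b)\), with the same function \(\nu_g\) for
\(\oo\) and \(\oo'\).  The right side of \((*)\) is thus
\[
\frac{q^{N^2}}{\card{\GL_N(k)}}\sum_{Z, a, d, v}
q^{2ga - d + Nv}\,\nu_g(Z)\vol(\mathcal B_{Z, a, d, v}),
\]
where \(\mathcal B_{Z, a, d, v}\) is the set of \(b \in \mathcal B\)
such that
\[
Z_b = Z, \qquad a(B_b) = a, \qquad d(B_b) = d, \qquad \ord\det b = v.
\]
By Remark \ref{rem:definable} and
Proposition \ref{prop:comm}(\ref{comm:width}), there is a single
Denef--Pas formula \(\varphi(b, e, \zeta)\), in which \(e\) consists of
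the level and \((a, d, v)\), which asserts that \(b \in \mathcal B\),
that the last three equalities hold, and that \(\zeta \in Z_b\).  This
formula does not involve \(g\).  By Lemma \ref{lem:volume}, for large
\(p\), each set \(\mathcal B_{Z, a, d, v}\) has the same volume for
\(\oo\) as for \(\oo'\).

Hence the left side of \((*)\) is the same for the two rings, for every
\(g\).  As a function of \(g\), it determines the set of numbers
\(\card\Gamma/\chi(1)\), together with \(\card\Gamma\) times the
multiplicity of each.  The largest of these numbers is \(\card\Gamma\).
The two groups therefore have the same character degrees, with the same
multiplicities, and so their group algebras are isomorphic.
\end{proof}

Recall that the representation zeta function of a profinite group \(K\)
is \(\zeta_K(s) = \sum \chi(1)^{-s}\), where \(\chi\) runs over the
continuous irreducible characters of \(K\).

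\begin{cor}
\label{cor:zeta}
Suppose that \(\Lie(\bG) \otimes \Q\) is perfect; for example, that
\(\bG\) is semisimple.  If \(p\) exceeds a constant depending only on
\(\bG\), then \(\zeta_{\bG(\oo)}\) is the same for all compact discrete
valuation rings \(\oo\) with residue field \(\F_q\) of characteristic
\(p\).  In particular, there are positive integers \(n_1, \dotsc, n_j\)
and rational functions \(f_1, \dotsc, f_j\) over \(\Q\) such that
\[
\zeta_{\bG(\F_q[[t]])}(s) = \sum_{i=1}^j n_i^{-s}f_i(p^{-s}),
\]
and this series has the same abscissa of convergence as its analogue
over the ring \(W(\F_q)\) of Witt vectors.
\end{cor}

\begin{proof}
By smoothness, \(\bG(\oo)\) surjects onto each \(\bG(\oo/\pp^r)\), and
every continuous irreducible representation factors through one of these
quotients.  By Theorem \ref{thm:onn}, the number of irreducible
characters of \(\bG(\oo)\) of a given degree thus depends only on \(q\).
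The compact \(p\)-adic analytic group \(\bG(W(\F_q))\) has perfect Lie
algebra, so its open subgroups have finite abelianisations.  For \(p\)
odd, the zeta function of such a group has the stated form
\cite[Theorem 1.1]{jaikin}.
\end{proof}

\end{document}
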